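\documentclass[11pt,leqno]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathcal E}
\newcommand{\LL}{\mathcal L}
\newcommand{\one}{\mathbf 1}
\newcommand{\sT}{\mathsf T}
\newcommand{\sF}{\mathsf F}
\newcommand{\st}{\mathsf t}
\newcommand{\sff}{\mathsf f}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Isotropization and the Ernst--Brito Conjecture for\\
Inelastic Hard Spheres with Restitution Coefficient $e\geq 1/2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

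\begin{document}
\maketitle

\begin{abstract}
We study the free cooling of a space-homogeneous gas of inelastic hard spheres in dimension three. For every restitution coefficient $e\in[1/2,1)$, we prove that the self-similar profile is unique and attracts every solution, in total variation and at an algebraic rate. The initial datum may be any centred probability measure with three moments other than a Dirac mass, and need not have any symmetry. The main step shows that the gas becomes isotropic faster than it cools. As a consequence, anomalous granular gases have a universal blow up profile, and we obtain an exact equivalent of their energy.
\end{abstract}

\section{Introduction}

The grains of a granular gas lose kinetic energy at each collision. If no energy is supplied, the gas cools and its velocity distribution concentrates on a Dirac mass. P.K.~Haff \cite{Haff} predicted that the energy decays like $t^{-2}$. M.~Ernst and R.~Brito \cite{EB} conjectured much more: after rescaling, the distribution should forget its initial value and approach a single profile, the \emph{homogeneous cooling state}. This state replaces the Maxwellian in granular hydrodynamics (see the textbook \cite{BP}). It is not explicit, and no analogue of the $H$-theorem is available to select it. The purpose of this article is to prove the conjecture for hard spheres in a range that includes strongly inelastic collisions.

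Let $e\in[1/2,1)$ be the restitution coefficient. We use throughout the parameters
\[
\eps=\frac{1-e}2\in\Big(0,\frac14\Big],\qquad \beta=1-\eps,\qquad b=\frac\beta2,\qquad
q=\frac b{1-b}=\frac{\beta}{1+\eps}\in\Big[\frac35,1\Big).
\]
Two grains with velocities $v,v_*\in\R^3$ collide at rate $|u|$, where $u=v-v_*$, and leave with velocities
\[
v'=v-b\,(u-|u|\sigma),\qquad v_*'=v_*+b\,(u-|u|\sigma),
\]
where $\sigma$ is uniformly distributed on $\Sp$. All integrals over $\Sp$ are normalized to mass one. For a test function $\psi$ we set
\[
A\psi(v,v_*)=|u|\int_{\Sp}\big(\psi(v')+\psi(v_*')-\psi(v)-\psi(v_*)\big)\,d\sigma .
\]
The granular gases equation is
\begin{equation}\label{boltz}
\partial_tf=Q(f,f),\qquad \langle Q(f,f),\psi\rangle=\frac12\iint A\psi\;f(dv)f(dv_*).
\end{equation}
We have $Q(f,f)=Q^+(f,f)-\nu_ff$, with
\[
\langle Q^+(f,g),\psi\rangle=\iiint|u|\,\psi(v')\,d\sigma\,f(dv)g(dv_*),\qquad
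\nu_f(v)=\int|v-v_*|\,f(dv_*).
\]
Mass and momentum are conserved, and we take them equal to $1$ and $0$. Since $A|\cdot|^2=-\beta\eps|u|^3$, the energy $\E(f)=\int|v|^2f(dv)$ satisfies $\E'\le-\sqrt2\,\beta\eps\,\E^{3/2}$, so that
\begin{equation}\label{haffup}
\E(f_t)\le 2\,(\beta\eps t)^{-2}.
\end{equation}
The natural self-similar velocity is therefore $tv$.

For inelastic Maxwell molecules, the conjecture was proved with Fourier metrics by A.~Bobylev, C.~Cercignani and G.~Toscani \cite{BCT}; see also \cite{BiCT}. For hard spheres, moment estimates are due to A.~Bobylev, I.~Gamba and V.~Panferov \cite{BGP}, and the Cauchy theory to S.~Mischler, C.~Mouhot and M.~Rodriguez Ricard \cite{MMR}. Mischler and Mouhot \cite{MM2} constructed a radial profile for each $e$ and proved Haff's law for data in $L^p$. R.~Alonso and B.~Lods \cite{AL} extended this law to data of finite entropy.

The closest result to ours is that of Mischler and Mouhot \cite{MM3}. By perturbing the elastic equation, they proved that the profile is unique for $e$ close to $1$, and that it attracts a given solution when $1-e$ is below a threshold depending on the initial datum. They left open whether bifurcations occur at larger inelasticity. More recently, R.~Alonso, V.~Bagland, J.A.~Ca\~nizo, B.~Lods and S.~Throm \cite{ABCLT} obtained uniqueness at strong inelasticity for a one-dimensional model close to Maxwell molecules.

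T.~Rey \cite{Rey} studied \emph{anomalous} gases, whose collision rate grows as they cool:
\begin{equation}\label{anom}
\partial_tf=\E(f)^{-\alpha}\,Q(f,f),\qquad\alpha\ge0 .
\end{equation}
For $\alpha>1/2$ the energy vanishes in finite time. Through an energy-dependent change of variables, he obtained bounds on the energy for $L^p$ data, and convergence to a unique blow up profile in the weakly inelastic regime of \cite{MM3}. He also asked whether the $L^p$ assumption could be removed.

\subsection{Functional Framework and Main Results}

For a signed measure $h$ we write $\|h\|_k=\int(1+|v|)^k|h|(dv)$, and $\bar h$ for the average of $h$ over rotations. Given a family $(h_t)$, we denote by $h_t^\sharp$ the image of $h_t$ under $v\mapsto tv$. For densities, $h_t^\sharp(w)=t^{-3}h_t(w/t)$.

\begin{definition}
A \emph{solution} of \eqref{boltz} is a family $(f_t)_{t\ge0}$ of centred probability measures such that $f_0\ne\delta_0$, $\|f_t\|_3$ is locally bounded, and $f_t=f_0+\int_0^tQ(f_s,f_s)\,ds$. A measure $G$ is a \emph{self-similar profile} if $(G_{1+t})_{t\ge0}$ is a solution, where $G_t$ is the image of $G$ under $v\mapsto v/t$.
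\end{definition}

The existence of solutions for integrable data, and of a radial profile, is recalled in Theorem~\ref{known}. Constants $C$ may depend on $e$ and on the solution. The exponents $\delta>0$ do not depend on the solution, and may decrease from line to line.

Our first result says that anisotropy decays faster than the gas cools.

\begin{theorem}\label{iso}
Let $e\in[1/2,1)$ and let $f$ be a solution of \eqref{boltz}. Then, for $t\ge1$:
\begin{enumerate}
\item[(i)] Haff's law holds, $C^{-1}t^{-2}\le\E(f_t)\le Ct^{-2}$;
\item[(ii)] $\|f_t^\sharp-\bar f_t^\sharp\|_{\dot H^{-3}}\le Ct^{-1/100}$;
\item[(iii)] there is $\delta>0$ such that $\|f_t^\sharp-\bar f_t^\sharp\|_k\le C_kt^{-\delta}$ for all $k\ge0$.
\end{enumerate}
\end{theorem}

From it we deduce the Ernst--Brito conjecture in the same range.

\begin{theorem}\label{main}
Let $e\in[1/2,1)$. Equation \eqref{boltz} has exactly one self-similar profile $G$. There is $\delta>0$ such that every solution satisfies
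\[
\|f_t^\sharp-G\|_k\le C_k\,t^{-\delta}\qquad\text{for all }t\ge1,\ k\ge0 .
\]
\end{theorem}

For anomalous gases this identifies the blow up profile and the cooling law. Solutions of \eqref{anom} are defined as above, up to the cooling time $T_c\le\infty$ at which the energy vanishes.

\begin{corollary}\label{cor}
Let $e\in[1/2,1)$, let $f$ solve \eqref{anom}, and set $V(t)=\int_0^t\E(f_s)^{-\alpha}ds$. As $t\to T_c$, the image of $f_t$ under $v\mapsto V(t)v$ converges to $G$ in every norm $\|\cdot\|_k$. With $c_G=\E(G)^{-1/2}$, one has
\[
\E(f_t)\sim
\begin{cases}
\big((1-2\alpha)\,c_G\,t\big)^{-2/(1-2\alpha)}&\text{if }\alpha<1/2\quad(T_c=\infty),\\
C\exp(-2c_Gt)&\text{if }\alpha=1/2\quad(T_c=\infty),\\
\big((2\alpha-1)\,c_G\,(T_c-t)\big)^{2/(2\alpha-1)}&\text{if }\alpha>1/2\quad(T_c<\infty).
\end{cases}
\]
\end{corollary}

Both theorems start from the identity
\begin{equation}\label{secant}
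Q(f,f)-Q(g,g)=\LL_{(f+g)/2}(f-g),\qquad
\langle\LL_mh,\psi\rangle=\iint A\psi\;h(dv)\,m(dv_*).
\end{equation}
The operator $\LL_m$ is an average of translates of $\LL_{\delta_0}$, which is homogeneous and commutes with rotations. In a translation invariant Hilbert norm, a nonlinear estimate thus reduces to an inequality on an explicit symbol. We use the $\dot H^{-3}$ norm, a relative of the Fourier metrics of \cite{BCT,BiCT} and of the energy distances of statistics \cite{SR}. Contraction alone would not be enough, since cooling by itself makes this norm decay like $t^{-3/2}$. We have to beat the exponent $3/2$, and for this reason we keep track of numerical constants.

\subsection{Plan of the Paper}

Section~\ref{s2} proves Theorem~\ref{iso}. We bound from below the spread of a solution in every direction, compute and estimate the symbol of $\LL_{\delta_0}$, and combine the two estimates. Section~\ref{s3} proves Theorem~\ref{main} and Corollary~\ref{cor} by comparing the law of the speed $|v|$ with time translates of a self-similar solution. The Appendix collects the known results we need.

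\section{Proof of Theorem \ref{iso}}\label{s2}

Let $f$ be a solution. By Lemma~\ref{moments}, all moments of $f_t^\sharp$ are bounded uniformly in $t>0$. We shall often use Duhamel's formula
\begin{equation}\label{duhamel}
f_t=e^{-N_{t_1,t}}f_{t_1}+\int_{t_1}^te^{-N_{s,t}}\,Q^+(f_s,f_s)\,ds,\qquad
N_{s,t}=\int_s^t\nu_{f_{s'}}\,ds'.
\end{equation}

\subsection{Preliminary Results}

For $\theta\in\Sp$ and $a\in\R$ we set
\[
M_f(\theta,a)=\int|v\cdot\theta-a|\,f(dv),\qquad\kappa=\frac{8+23\eps}{30}.
\]

\begin{lemma}\label{pointwise}
\emph{(i)} If $\psi(v)=|v|$, then $A\psi\ge-\kappa\,(|v||v_*|-v\cdot v_*)$.

\emph{(ii)} If $\psi(v)=|x|$ with $x=v\cdot\theta-a$, then
\[
A\psi\ge-4(1-b)(xx_*)_-+\frac1b\Big(b|u|-\frac{|x|+|x_*|}2\Big)_+^2 .
\]
\end{lemma}

\begin{proof}
The velocity $v'$ is uniform on the sphere of centre $c=(1-b)v+bv_*$ and radius $b|u|$.

(i) The mean of $|\cdot|$ over a unit sphere centred at distance $r$ from the origin is $\Phi(r)=1+r^2/3$ if $r\le1$, and $\Phi(r)=r+1/(3r)$ if $r\ge1$. Let $\gamma=\max\{2/15,\,1/3-q/4\}$. We claim that
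\begin{equation}\label{scalar}
\sqrt{r^2+d}-\Phi(r)\le\gamma d\qquad\text{for }r\ge0,\ 0\le d\le1/q .
\end{equation}
For $r\le1$, maximizing in $\sqrt{r^2+d}$ bounds the left side by $d/3-1/4$, which is at most $\gamma d$. The bound $d/3-1/4$ persists for $r\ge1$ whenever $d\ge5/4$. Indeed, the left side is then nonincreasing in $r$, because $(1+5y/4)(1-y/3)^2\ge1$ on $[0,1]$. If $d\le5/4$ and $1\le r\le3$, the function $\sqrt{r^2+d}-2d/15$ increases with $d$ and is at most $\Phi(r)$ at $d=5/4$. If $d\le5/4$ and $r\ge3$, the left side of \eqref{scalar} is at most $(d/2-1/3)/r\le2d/15$. This proves the claim.

With $D=|v||v_*|-v\cdot v_*\le|u|^2/2$, we have $|c|^2+2b(1-b)D=((1-b)|v|+b|v_*|)^2$. After scaling, \eqref{scalar} gives
\[
|u|\int|v'|\,d\sigma\ge|u|\big((1-b)|v|+b|v_*|\big)-2(1-b)\gamma D .
\]
We add the same inequality for $v_*'$ and note that $4(1-b)\gamma=\max\{\frac4{15}(1+\eps),\frac16(1+7\eps)\}\le\kappa$.

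(ii) Put $y=b|u|$ and $z=(1-b)x+bx_*$. Since $x'$ is uniform on $[z-y,z+y]$,
\[
y\int|x'|\,d\sigma=y|z|+\tfrac12(y-|z|)_+^2 .
\]
This is a $\frac12$-Lipschitz function of $z^2=((1-b)|x|+b|x_*|)^2-4b(1-b)(xx_*)_-$. Replacing $|z|$ by $(1-b)|x|+b|x_*|$ therefore increases it by at most $2b(1-b)(xx_*)_-$. We add the same estimate for $x_*'$ and use the convexity of $(\cdot)_+^2$.
\end{proof}

\begin{proposition}\label{spread}
There is $t_0>0$ such that, with $\ell(t)=2/(\kappa(t+t_0))$,
\[
\int|v|\,f_t(dv)\ge\ell(t),\qquad\inf_{\theta,a}M_{f_t}(\theta,a)\ge0.4\,\ell(t)\qquad\text{for }t\ge1 .
\]
\end{proposition}

\begin{proof}
By \eqref{duhamel}, $f_1$ is not carried by a plane. Hence $\inf M_{f_1}>0$ and
\[
\nu_{f_1}(w)-|w|\ge\int\frac{|v\times w|^2}{2|w|^2|v-w|}\,f_1(dv)\ge\frac1{C(1+|w|)} .
\]
Since $y\coth y-y\le1/(1+y)$, we can choose $t_0$ so large that the inequalities
\begin{equation}\label{coth}
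\nu_{f_t}(w)\ge|w|\coth\frac{|w|}{\ell(t)},\qquad M_{f_t}\ge0.4\,\ell(t)
\end{equation}
hold at $t=1$. Lemma~\ref{pointwise}(i), translated by $w$, gives $\partial_t\nu(w)\ge-\frac\kappa2(\nu(w)^2-|w|^2)$. The function $|w|\coth(|w|/\ell)$ solves the corresponding equation, so the first inequality in \eqref{coth} holds for all $t\ge1$. Letting $w\to0$ gives $\int|v|f_t\ge\ell$. As $y\coth y$ is convex and increasing, Jensen's inequality then yields $\iint|u|f_tf_{t*}\ge\ell\coth1\ge1.3\,\ell$.

Lemma~\ref{pointwise}(ii) and Jensen's inequality now give, for each $(\theta,a)$,
\[
\partial_tM\ge-(1-b)M^2+\frac1{2b}(1.3\,b\ell-M)_+^2 .
\]
The function $0.4\,\ell$ is a subsolution. Indeed $\ell'=-\kappa\ell^2/2$ and $\kappa\ge(4-7b)/3$, so that
\[
0.2\,\kappa-0.16(1-b)+\frac{(1.3b-0.4)^2}{2b}\ge0.538\,b+\frac{0.08}b-0.414>0 .\qedhere
\]
\end{proof}

Together with \eqref{haffup}, this proves Theorem~\ref{iso}(i). It also gives $\nu_{f_t}\ge0.4\,\ell(t)\ge1/(t+t_0)$. Moreover $Q^+(f,f)(|v|\le a)\le a/b$, because each coordinate of $v'$ is uniform on an interval of length $2b|u|$. By \eqref{duhamel}, for $1\le s\le t$,
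\begin{equation}\label{survival}
e^{-N_{s,t}}\le C\,\frac st,\qquad f_t(|v|\le a)\le C\Big(at+\frac1t\Big).
\end{equation}

\subsection{The Symbol of the Collision Operator}

Let $h$ be a signed measure with finite moments, zero mass and zero momentum. Set
\[
H(\theta,a)=\int(v\cdot\theta-a)_+\,h(dv),\qquad
\|h\|_*^2=\int_{\Sp}\!\int_0^\infty H^2\,da\,d\theta=\frac12\int_{\Sp}\!\int_\R H^2\,da\,d\theta .
\]
The two integrals agree because $H(-\theta,-a)=H(\theta,a)$. Since $\partial_a^2H$ is the marginal of $h$ in the direction $\theta$, the norm $\|\cdot\|_*$ is a constant multiple of the $\dot H^{-3}$ norm. We write $(\cdot,\cdot)_*$ for its scalar product. The central estimate is the following.

\begin{proposition}\label{coercive}
Let $c_\eps=0.45+1.28\,\eps$. If in addition $\int|v|^2h(dv)=0$, then for every probability measure $m$ with finite moments,
\[
-(\LL_mh,h)_*\ge\frac{c_\eps}2\int_{\Sp}\!\int_\R M_m\,H^2\,da\,d\theta\ge c_\eps\,(\inf M_m)\,\|h\|_*^2 .
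\]
\end{proposition}

To prove it, let $p_l$ be the Legendre polynomial of degree $l$, and
\begin{equation}\label{mu}
\mu_l(s)=\int_0^1x^sp_l(x)\,dx=\frac{\sqrt\pi\,\Gamma(s+1)}{2^{s+1}\,\Gamma(\frac{s-l+2}2)\,\Gamma(\frac{s+l+3}2)} .
\end{equation}
Thus $\mu_0=1/(s+1)$, $\mu_1=1/(s+2)$ and $\mu_{l+2}/\mu_l=(s-l)/(s+l+3)$. With $\zeta=s+2$ we set
\begin{equation}\label{Lambda}
\Lambda=(s+1)\frac{\mu_l(s)}{\mu_l(s+1)}
=\frac{(\zeta-l)(\zeta-l+2)\cdots(\zeta+l)}{(\zeta-l+1)(\zeta-l+3)\cdots(\zeta+l-1)} .
\end{equation}
Let $Y$ be a spherical harmonic of degree $l$ and $\psi_s(v)=|v|^sY(v/|v|)$, with $\Re s>0$. The Funk--Hecke formula gives $A\psi_s(v,0)=(\lambda(s)-1)\psi_{s+1}(v)$, where
\[
\lambda(s)=\lambda^\circ(s)+2\beta^s\mu_l(s+1),\qquad\lambda^\circ(s)=\int_{\Sp}|v'|^sp_l(\cos\chi)\,d\sigma .
\]
In the last integral $|v|=1$, $v_*=0$, and $\chi$ is the angle between $v$ and $v'$. The other term comes from $v_*'$: its cosine $x$ with $v$ has density $2x$ on $[0,1]$, and $|v_*'|=\beta x$. We define the symbol
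\[
\Sigma_l(s)=\frac{\Lambda\,(1-\lambda(s))}{s-1}.
\]

\begin{lemma}\label{symbol}
For all $l\ge0$ and all real $\tau\ne0$, one has $\Re\Sigma_l(1+i\tau)\ge c_\eps$.
\end{lemma}

This lemma is proved in the next subsection.

\begin{proof}[Proof of Proposition \ref{coercive}]
The assumptions on $h$ and the norm are translation invariant, and the first inequality is linear in $m$. We may therefore take $m=\delta_0$. Let $\widetilde H$ be the transform of $\LL_{\delta_0}h$. Let $H_Y(a)$ and $\widetilde H_Y(a)$ be the coefficients of $H$ and $\widetilde H$ along a real spherical harmonic $Y$ of degree $l$. They are bounded and rapidly decreasing. By Parseval's identity it is enough to show that
\begin{equation}\label{mode}
-\int_0^\infty\widetilde H_YH_Y\,da\ge c_\eps\int_0^\infty aH_Y^2\,da .
\end{equation}
For $\Re s>1$, the Funk--Hecke formula gives
\[
\mathcal H(s):=\int_0^\infty a^{s-1}H_Y\,da=\frac{\mu_l(s+1)}{2s(s+1)}\int\psi_{s+1}\,dh,\qquad
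\int_0^\infty a^{s-2}\widetilde H_Y\,da=-\Sigma_l(s)\mathcal H(s).
\]
Plancherel's theorem for the Mellin transform yields, for $0<\eta\le1/2$,
\[
-\int_0^\infty a^{2\eta}\widetilde H_YH_Y\,da
=\frac1{2\pi}\int_\R\Re\Sigma_l(1+\eta+i\tau)\,|\mathcal H(1+\eta+i\tau)|^2\,d\tau .
\]
We let $\eta\to0$. In the strip $1\le\Re s\le3/2$ the symbol is bounded away from $s=1$, where there are three cases.
\begin{itemize}
\item For odd $l$ there is no pole, since $\lambda(1)=1$ if $l=1$, and $\Lambda$ vanishes at $s=1$ if $l\ge3$.
\item For even $l\ne2$ the pole has order at most two and $\mathcal H(1)=0$, so the integrand stays bounded. Here we use $\int|v|^2dh=0$ if $l=0$, and $\mu_l(2)=0$ if $l\ge4$.
\item For $l=2$ the pole is simple. Its residue $\frac{15}8(1-\lambda(1))$ is positive, because $\lambda(1)\le\sqrt{17/32}+4/15<1$. The polar part has nonnegative real part for $\eta>0$ and zero real part for $\eta=0$, so it may be discarded.
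\end{itemize}
In all cases, the left side of \eqref{mode} is at least $\frac1{2\pi}\int\Re\Sigma_l(1+i\tau)|\mathcal H(1+i\tau)|^2d\tau$. Lemma~\ref{symbol} and Plancherel's theorem give \eqref{mode}.
\end{proof}

\subsection{Lower Bound on the Symbol}

We now prove Lemma~\ref{symbol}. By conjugation we may assume $\tau>0$. Put
\[
s=1+i\tau,\qquad\zeta=3+i\tau,\qquad U=\tau^2,\qquad L=l(l+1),\qquad
K=\frac1{2b(1-b)}=\frac{(1+q)^2}{2q}.
\]

\paragraph{Step 1: an explicit formula.}
Let $P$ be the multiple of ${}_2F_1(-l,l+1;1+\zeta;\frac{1+x}2)$ with $P(0)=1$. It is a polynomial of degree $l$ and solves
\begin{equation}\label{ode}
(1-x^2)P''+2(\zeta-x)P'+LP=0 .
\end{equation}
The classical values of this hypergeometric function at $1/2$ and $1$ \cite[\S15.4]{DLMF} show that the normalization is possible and that $P(1)=(s+1)\mu_l(s)$.

By Kirchhoff's formula, $t\int\psi_s(w+t\sigma)\,d\sigma$ solves the wave equation for $|t|<|w|$. It has the form $\psi_{s+1}(w)\,y(t/|w|)$, where
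\[
(1-x^2)y''+2(\zeta-1)xy'+\big(L-\zeta(\zeta-1)\big)y=0,\qquad y(0)=0,\quad y'(0)=1 .
\]
By \eqref{ode}, the functions $(1\pm x)^\zeta P(\pm x)$ solve this equation. Their difference is therefore $2(\zeta+P'(0))y$. Since $\lambda^\circ=b^{-1}(1-b)^{s+1}y(q)$, we obtain
\[
(\zeta+P'(0))\,\lambda^\circ=K\big(P(q)-\eps^\zeta P(-q)\big).
\]
As $b\to1/2$ we have $\lambda^\circ\to2\mu_l(s+1)$, because $v'$ and $v_*'$ then have the same law. This identifies $\zeta+P'(0)=\Lambda$. Writing $X=\Im P'(0)/\tau$, we conclude that
\begin{equation}\label{formula}
\Re\Sigma_l=1+X-\frac1\tau\Im\big[KP(q)-K\eps^\zeta P(-q)+2\beta^sP(1)\big].
\end{equation}

\paragraph{Step 2: the degrees $l\le3$.}
We denote by $[x_0;x_1]$ the affine function of $\eps$ equal to $x_0$ at $\eps=0$ and to $x_1$ at $\eps=1/4$. Thus $1-c_\eps=[0.55;0.23]$. We have $P(x)=1-\sum_kc_k(x)/(\zeta-k)$, with $c_k$ and $d_k=Kc_k(q)$ given in the table below.

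Let $\omega=\ln(1/\eps)$. We use $c_k(-x)=-c_{-k}(x)$ and $|\Im(e^{-i\tau\omega}/(j+i\tau))|\le\tau(1+j\omega)/(j^2+U)$ for $j>0$. Then \eqref{formula} gives
\begin{equation}\label{low}
\Re\Sigma_l\ge1-K\eps^3\omega+\sum_k\frac{\gamma_k}{(3-k)^2+U}-\frac2\tau\Im[\beta^sP(1)],
\end{equation}
where $\gamma_k=c_k'(0)-d_k-\eps^3(1+(3-k)\omega)\,|d_{-k}|$.
\[
\renewcommand{\arraystretch}{1.25}
\begin{array}{c|c|c|c|c}
l&k&c_k(x)&d_k&\text{lower bound for }\gamma_k\\\hline
1&0&x&2(1+\eps)^{-2}&[-1;-0.39]\\\hline
2&1&\frac32x(1-x)&6\eps(1+\eps)^{-3}&[0.73;0.55]\\
2&-1&\frac32x(1+x)&6(1+\eps)^{-3}&[-4.5;-1.66]\\\hline
3&2&\frac{15}8x(1-x)^2&15\eps^2(1+\eps)^{-4}&1.26\\
3&0&\frac34x(3-5x^2)&\frac38(1+q)^2(3-5q^2)&1\\
3&-2&\frac{15}8x(1+x)^2&15(1+\eps)^{-4}&[-13.125;-4.32]
\end{array}
\]
To obtain the last column, note that $d_{1-l}$ is convex in $\eps$ and that the other $d_k$ are largest at $\eps=1/4$. Except for $(l,k)=(3,0)$, the term containing $\eps^3$ increases on $(0,1/4]$ after division by $\eps$. In the exceptional row we use $d_0\le1.152$ and $\eps^3(1+3\omega)\le0.081$. In the same way, $K\eps^3\omega\le[0;0.0463]$.

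For $l=0,1,2,3$, the value $P(1)$ is respectively
\[
1,\qquad\frac{6+U+i\tau}{9+U},\qquad\frac{4+U+3i\tau}{16+U},\qquad\frac{U(1+U)+i\tau(30+6U)}{(9+U)(25+U)} .
\]
Its modulus is at most $1$ and its argument $\vartheta$ lies in $[0,\pi/2]$. With $\omega'=\ln(1/\beta)$, the last term of \eqref{low}, sign included, equals $2\beta|P(1)|\sin(\tau\omega'-\vartheta)/\tau$.

If $\tau\omega'\ge\vartheta$, the inequality $\sin y\ge-0.22y$ for $y\ge0$ bounds this term below by $-0.44\beta\omega'\ge-0.095$. If $\tau\omega'<\vartheta$, the inequality $\tan y\ge y$ bounds it below by $-2\beta(\Im P(1)/\tau-\omega'\Re P(1))$. By convexity of $\beta\ln\beta$, for $l=1,2,3$ this is at least
\[
-\frac{[2;0]}{9+U},\qquad-\frac{[6;2.78]}{16+U},\qquad\frac{3\beta}{9+U}-\frac{15\beta}{25+U}.
\]

Each of the two resulting lower bounds for $\Re\Sigma_l$ is affine in $\eps$. It suffices to check both at $\eps=0$ and $\eps=1/4$, for all $U\ge0$. We use the Cauchy--Schwarz inequality in the form
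\[
\frac B{j+U}-\frac{B'}{j'+U}\le\frac{(\sqrt B-\sqrt{B'})^2}{j-j'}\qquad(j>j').
\]
In the second bound for $l=3$, we first merge the two positive fractions by convexity. Their sum is at least $5.26/(7.09+U)$ at $\eps=0$, and at least $4.51/(6.77+U)$ at $\eps=1/4$. This gives
\[
1-\Re\Sigma_l\le[0.1;0.142],\quad[0.34;0.185],\quad[0.48;0.202],\quad[0.51;0.229]
\]
for $l=0,1,2,3$ respectively. Each of these is below $[0.55;0.23]$.

\paragraph{Step 3: a lower bound on $X$ for $l\ge4$.}
From now on $L\ge20$. The zeros and poles in \eqref{Lambda} interlace, so that $-P'(0)=\sum_k\rho_k/(\zeta-k)$ with $\rho_k=\rho_{-k}>0$. Hence $X=\sum_k\rho_k/((3-k)^2+U)$. The derivatives $P_n=P^{(n)}$ satisfy
\begin{equation}\label{oden}
(1-x^2)P_{n+2}+2(\zeta-(n+1)x)P_{n+1}+(L-n(n+1))P_n=0 .
\end{equation}
At $x=0$ this gives $-P'(0)=L/(2\zeta-(L-2)/(2\zeta-(L-6)/(2\zeta-\cdots)))$. Expanding at $\zeta=\infty$ shows that $\sum\rho_k=L/2$, and that the probability $2\rho_k/L$ has moments $m_2=(L-2)/4$ and $m_4=m_2(L-4)/2$. By the Cauchy--Schwarz inequality,
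\[
\frac L{2X}\le\min_{c\in\R}\sum_k\frac{2\rho_k}L(1+ck)^2\big((3-k)^2+U\big)
=U+\frac{L+34}4-\frac{9(L-2)}{U+7+L/2}.
\]
With $y=U/L$, the last fraction is at least $162/(17+20y)$, and $34-648/(17+20y)\le20.4\,y$. Therefore
\begin{equation}\label{Xlow}
\frac2X\le1+5.02\,\frac UL .
\end{equation}

\paragraph{Step 4: the case $l\ge4$ and $X\ge1.2$.}
The number $\Lambda/(i\tau)$ has real part $1+X$. By \eqref{Lambda}, it is a real multiple of $\prod_{j\in\{l-2,l,l+2\}}\frac{j+1+i\tau}{j+i\tau}$. Each factor has argument at most $\frac12(j(j+1))^{-1/2}$ in absolute value, for a total below $0.4$. Thus $|\Lambda|/\tau\le(1+X)/0.92$.

We use the sharp Bernstein inequality $|p_l(\cos\chi)|\le(\frac\pi2(l+\frac12)\sin\chi)^{-1/2}$, see \cite{Lorch}. If $\phi$ is the angle between $\sigma$ and $v$, then $|v'|\sin\chi=b\sin\phi$ and $|v'|^2=(1-b)^2+b^2+2b(1-b)\cos\phi$. By Jensen's inequality,
\[
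|\lambda^\circ|\le\Big(\frac4{9\pi b}\Big)^{1/2}\big((1-b)^2+b^2\big)^{3/4}\int_0^{\pi/2}\!\sqrt{\sin\phi}\,d\phi\le0.46,
\]
the worst case being $b=3/8$. Next, $|\mu_{l+2}|\le|\mu_l|$ and
\[
|\mu_4(s+1)|^2\le\frac U{(25+U)(49+U)}\le\frac1{144},\qquad
|\mu_5(s+1)|^2\le\frac{1+U}{(36+U)(64+U)}\le\frac1{144}.
\]
Hence $\Re\Sigma_l\ge2.2\,\big(1-(0.46+\beta/6)/0.92\big)\ge[0.7;0.8]\ge c_\eps$.

\paragraph{Step 5: the case $l\ge4$ and $X\le1.2$.}
Here we estimate \eqref{formula} by energy identities. Let $j_n=\Im(\overline{P_n}P_{n+1})$. Multiplying \eqref{oden} by $\overline{P_{n+1}}$ gives
\[
(L-n(n+1))\,j_n=2\tau|P_{n+1}|^2+(1-x^2)j_{n+1}.
\]
Since $j_l=0$, all $j_n$ are nonnegative on $[-1,1]$. In particular $|P'(0)|^2\le LX/2$. From \eqref{ode} we also get
\begin{gather*}
\frac d{dx}\big[(1-x^2)|P'|^2+L|P|^2\big]=-(12-2x)|P'|^2,\\
\frac d{dx}\Big[\Big(\frac{1+x}{1-x}\Big)^3\big((1-x^2)j_0+\tau|P|^2\big)\Big]
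=\Big(\frac{1+x}{1-x}\Big)^3\frac{6\tau|P|^2}{1-x^2}\ge0 .
\end{gather*}
The second identity, integrated over $[-q,0]$, gives $\eps^3|P(-q)|^2\le1+X$. The first, integrated over $[0,q]$, gives
\[
|P(q)|^2+\frac{12-2q}{qL}\,|P(q)-1|^2\le1+\frac X2 .
\]
With $r=qL/(qL+12-2q)\ge1/2$, this reads $|P(q)-(1-r)|^2\le r(r+X/2)\le r^2(1+X)$. Consequently
\[
\big|\Im[KP(q)-K\eps^\zeta P(-q)]\big|\le B\sqrt{1+X},\qquad B=Kr+K\eps^{3/2}.
\]
We have
\[
B\le\frac{(1+q)^2L}{2(12+q(L-2))}+\frac23(1-q)\le\frac{12(L+2)}{5(L+18)},
\]
because the middle expression is convex in $q$, and larger at $q=3/5$ than at $q=1$. Hence $B^2\le0.0966\,L$ for $L\ge20$.

We claim that $B\sqrt{1+X}\le\tau(X+0.07)$. By \eqref{Xlow}, it suffices that $(2-X)(X+0.07)^2\ge0.485\,X(1+X)$, which follows from
\[
X^2(1.375-X)-0.21X+0.0098\ge0 .
\]
On $[0,0.2]$ this holds because $1.175X^2-0.21X+0.0098$ has no real root. On $[0.2,1.2]$ it holds because $X(1.375-X)\ge0.21$.

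Finally, \eqref{Xlow} gives $U\ge2$. Since $P(1)=(s+1)\mu_l(s)$ and $|\mu_{l+2}|\le|\mu_l|$,
\[
\frac{|P(1)|^2}U\le\max\Big\{\frac{U+5/2}{(16+U)(36+U)},\ \frac{4+U}{(25+U)(49+U)}\Big\}\le0.106^2 .
\]
Formula \eqref{formula} now gives $\Re\Sigma_l\ge0.93-0.212\beta=[0.718;0.771]\ge c_\eps$. This completes the proof of Lemma~\ref{symbol}.\qed

\subsection{Decay of the Anisotropy}

Let $h=f_t-\bar f_t$ and $m=(f_t+\bar f_t)/2$. The measure $h$ has zero mass, momentum and energy. It is orthogonal to radial measures, since its transform has zero mean in $\theta$. By \eqref{secant},
\[
\frac12\frac d{dt}\|h\|_*^2=\big(Q(f,f)-Q(\bar f,\bar f),h\big)_*=(\LL_mh,h)_* .
\]
The function $M_{\bar f}$ is even and convex in $a$, with minimum $\frac12\int|v|f$. Proposition~\ref{spread} thus gives $M_m\ge0.45\,\ell(t)$, and Proposition~\ref{coercive} gives
\[
\frac12\frac d{dt}\|h\|_*^2\le-\frac{0.9\,c_\eps}{\kappa\,(t+t_0)}\|h\|_*^2,\qquad
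\frac{0.9\,c_\eps}\kappa=\frac{12.15+34.56\,\eps}{8+23\,\eps}>1.51 .
\]
Since $\|h^\sharp\|_*=t^{3/2}\|h\|_*$, this proves Theorem~\ref{iso}(ii).

To pass to total variation we iterate the gain term, an idea used for elastic collisions in \cite{Abr,MW}.

\begin{lemma}\label{regular}
There is a numerical constant $p$ such that, for $t\ge1$ and $t^{-1/2}\le\eta\le1$, one can write $f_t^\sharp=g+r$ with $\|g\|_{W^{1,1}}\le C\eta^{-p}$ and $\|r\|_0\le C\sqrt\eta$.
\end{lemma}

\begin{proof}
We use \eqref{duhamel} with $t_1=1$. By \eqref{survival}, $e^{-N_{s,t}}$ is bounded by $Cs/t$ and has Lipschitz constant at most $Cs$. Consider $|u|e^{-N_{s,t}}$ times the uniform law on a sphere of radius $b|u|$. Each of its one-dimensional marginals has a density of total variation at most $C(s/t)(1+t|u|)$. Integrating in $v$, $v_*$ and $s$, we find that every marginal of $f_t^\sharp$ is the sum of a function bounded in $BV$ and a measure of mass $O(1/t)$.

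In \eqref{duhamel}, the initial term and the times $s\le\eta t$ contribute a mass $O(\eta)$. For $s\ge\eta t\ge1/\eta$, let $g_s$ be the mollification of $f_s$ at scale $\eta/s$. The marginals of $f_s^\sharp-g_s^\sharp$ are then $O(\eta)$ in total variation, and $O(\sqrt\eta)$ with a linear weight.

We now use Carleman's representation. One has $v'=v+\Delta n$, where $\Delta=-\beta u\cdot n>0$ and $n\in\Sp$ occurs at rate $4(u\cdot n)_-\,dn$. If $F(n,\cdot)$ is the marginal of $g$ in the direction $n$, it follows that
\begin{equation}\label{carleman}
Q^+(\delta_v,g)(v+\Delta n)=\frac1{\pi\beta^2\Delta}\,F\Big(n,\,v\cdot n+\frac\Delta\beta\Big).
\end{equation}
This gives $\|Q^+(f_s,f_s-g_s)\|_0\le C\sqrt\eta/s$, which contributes $O(\sqrt\eta)$ to $f_t$. Moreover, $g_s^\sharp$ is a Schwartz function whose seminorms are bounded by powers of $1/\eta$, and $\Delta^{-2}$ is locally integrable in $\R^3$. So \eqref{carleman} bounds the rescaled $W^{1,1}$ norm of $\int_{\eta t}^te^{-N_{s,t}}Q^+(f_s,g_s)\,ds$ by a power of $1/\eta$.
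\end{proof}

The same decomposition holds for $\bar f_t^\sharp$. If $\chi_\lambda$ is a mollifier at scale $\lambda\le1$, then
\begin{equation}\label{interp}
\|h^\sharp\|_0\le\|h^\sharp*\chi_\lambda\|_0+C\lambda\eta^{-p}+C\sqrt\eta .
\end{equation}
Splitting at radius $R$ gives $\|h^\sharp*\chi_\lambda\|_0\le CR^{3/2}\lambda^{-3}\|h^\sharp\|_*+C/R$. We take $R=1/\eta$, $\lambda=\eta^{p+1}$, and $\eta$ a small negative power of $t$. This proves Theorem~\ref{iso}(iii) for $k=0$. The other values of $k$ follow from the moment bounds and the Cauchy--Schwarz inequality.\qed

\section{Proof of Theorem \ref{main}}\label{s3}

By Theorem~\ref{iso}, it remains to identify the law of the speed. We shall show that $\LL_m$ preserves the stochastic order of speeds, provided that the radial background $m$ has itself been produced by collisions.

\subsection{The Law of the Post-collisional Speed}

Let $v$ and $v_*$ be independent and uniform on the spheres of radii $x>0$ and $y>0$. Write $v'=v+\Delta n$ as above, and set
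\[
\rho=|v'|,\qquad\rho_*^2=y^2+\frac{x^2-\rho^2}q,\qquad\xi_\pm=|\eps x\pm\beta y| .
\]
The variables $v\cdot n=\frac{\rho^2-x^2}{2\Delta}-\frac\Delta2$ and $v_*\cdot n=\frac{\rho^2-x^2}{2\Delta}+\frac\Delta{2q}$ are uniform on $[-x,x]$ and $[-y,y]$. Changing variables, we find that the speed $\rho$ is produced at the rate
\[
\frac{\rho\,W(x,y,\rho)}{\beta^2xy}\,d\rho,
\]
where $W$ is the length of $[\,|x-\rho|,\,x+\rho\,]\cap[\,q|y-\rho_*|,\,q(y+\rho_*)\,]$, and $W=0$ if $\rho_*^2<0$.

At the two ends of the first interval, $|v_*\cdot n|=|\rho\mp\eps x|/\beta$. Comparing with $y$ shows which ends lie in the second interval. When neither does, the second interval is inside the first or disjoint from it, and continuity in $\rho$ decides which. The result is
\begin{equation}\label{W}
W=\begin{cases}
2\min(x,\rho)\,\one_{\beta y>\eps x}&\text{if }\rho<\xi_-\quad\text{(inner zone)},\\
q(y+\rho_*)-|x-\rho|&\text{if }\xi_-<\rho<\xi_+\quad\text{(middle zone)},\\
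2q\min(y,\rho_*)\,\one_{\eps y<(1+\eps)x}&\text{if }\rho>\xi_+\quad\text{(outer zone)}.
\end{cases}
\end{equation}
At $\rho=\xi_\pm$ we have $\rho_*=|(1+\eps)x\mp\eps y|$. Hence, in the middle zone,
\begin{equation}\label{rhostar}
\rho_*\le(1+\eps)x+\eps y,\qquad\text{and}\qquad\rho_*\ge\rho\ \text{ if }\rho<x .
\end{equation}
On its support, $W$ is the minimum of $2x$, $2\rho$, $2qy$, $2q\rho_*$ and $q(y+\rho_*)-|x-\rho|$, so it is concave in $\rho$ there. It is nondecreasing on $[0,x]$ and equals $2\min(x,qy)$ at $\rho=x$. On $[x,\infty)$ it is nonincreasing, while $W^2+4\rho^2$ is nondecreasing.

\begin{definition}
A finite measure is \emph{admissible} if it is a superposition of measures $e^{-N}Q^+(g,g)$, where $g$ is a radial probability measure and $N$ is a nondecreasing concave function of $|v|^2$.
\end{definition}

The mean of $|u|$ over the two spheres is $\nu(x,y)=\max(x,y)+\min(x,y)^2/(3\max(x,y))$, which is nondecreasing and concave in $x^2$. So the integral in \eqref{duhamel} is admissible whenever it is built from radial measures.

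\begin{lemma}\label{shape}
Let $m$ be admissible, and let $R\,w(R)\,dR$ be its image under $v\mapsto|v|$. For almost every $R$:
\begin{enumerate}
\item[(a)] $w(\rho)/\rho\ge\frac12\,w(R)/R$ for almost every $\rho<R$;
\item[(b)] $\int_{\theta R}^\infty w\ge\frac12(1-\theta^2)\,R\,w(R)$ for $0\le\theta\le1/2$;
\item[(c)] $\int_{\theta R}^\infty w+\int_{\theta R}^Rw\ge1.05\,R\,w(R)$ for $\theta=0.21$.
\end{enumerate}
\end{lemma}

\begin{proof}
By linearity we may take $w=e^{-N}S$, with $S=W(x,y,\cdot)+W(y,x,\cdot)$ and $x\ge y>0$. The case $y=0$ follows by dividing by $y$ and passing to the limit. We call $W(x,y,\cdot)$ \emph{full} if $\beta y\ge\eps x$. Its support then starts at $0$, and $W/\rho$ is nonincreasing. The term $W(y,x,\cdot)$ is always full. If $W(x,y,\cdot)$ is not, then $\xi_+\le x/2$ and \eqref{W} gives
\begin{equation}\label{notfull}
W(x,y,\rho)\le\min(\rho,2y)\le2\min(\rho,y)=W(y,x,\rho)\qquad\text{for }\rho\le2x/3 .
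\end{equation}
Since $W(x,y,\cdot)$ is then nonincreasing beyond $\xi_+$, this proves (a).

For (b) and (c), scale to $R=1$ and write the left side as $\int\chi w$. There is $\mu\ge0$ such that $e^{N(1)-N(\rho)}\ge1-\mu(\rho^2-1)$. It is therefore enough to find $0\le\phi\le S/S(1)$ such that $\int\chi\phi$ is at least the required constant and
\begin{equation}\label{balance}
\int\chi\,\phi\,(\rho^2-1)\,d\rho\le0 .
\end{equation}
We may also do this for each term of $S$ separately. Note that $\int_1^{1+\eta}(\rho^2-1)\,d\rho=\eta^2+\eta^3/3$.

\emph{Case 1: a full term $W(x,y,\cdot)$, with $x$ and $y$ in either order.} For (b), take $\phi=\rho\one_{\rho<1}$. For (c), let $\rho_0=\min(1,x,\xi_+)$, $\rho_1=\max(1,x)$ and $d=\rho_1-\rho_0$. If $d>0.1$, shrink $[\rho_0,\rho_1]$ to an interval of length $d=0.1$ containing $1$. We may take $\phi=\min(1,\rho/\rho_0)$ on $[0,\rho_1]$, which gives
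\[
\int\chi\phi=1+d-\theta^2/\rho_0\ge0.951+d .
\]
This is enough if $d=0.1$.

If $d<0.1$, put $d_1=(1-x)_+$ and $d_2=\beta(x-y)_+$, so that $d_1+d_2\le d$. The monotonicity of $W^2+4\rho^2$ gives
\[
\tfrac14W(\rho_1)^2\ge0.36\big(1-d_1-\tfrac43d_2\big)^2-2d_1\ge D:=0.36-2.72\,d .
\]
It also allows us to extend $\phi$ beyond $\rho_1$ by $(1-(\rho^2-\rho_1^2)/D)_+^{1/2}$. Since $\rho_1^2+D\le1.36$, this adds a mass between $0.285D$ and $D/3$, and the total exceeds $1.05$. In \eqref{balance}, the part $\rho<1$ is at most $-0.45$ and the part $\rho>1$ is at most $0.08$.

\emph{Case 2: $\beta y<\eps x$ and $x\ge9/4$.} We treat the sum $S$. By \eqref{notfull}, $S/S(1)$ is at least $\min(2\rho/3,1/2)$ on $[0,1]$ and at least $1$ on $[1,3/2]$. For (c), this choice of $\phi$ gives $\int\chi\phi>1.09$, and the two parts of \eqref{balance} are at most $-0.298$ and $0.292$. For (b), take $\phi=\rho/2$ on $[0,1]$ and $\phi=1$ on $[1,1+\eta]$, with $\eta=(1-\theta^2)/4$. Then $\int\chi\phi=2\eta$, and \eqref{balance} reads $\eta^2+\eta^3/3\le2\eta^2$.

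\emph{Case 3: $\beta y<\eps x$ and $x<9/4$.} By Case 1, only $W(x,y,\cdot)$ remains. On $[0,1]$, let $\phi$ vanish up to $\xi_-$, rise linearly to $1$ at $\min(\xi_+,1)$, and then stay equal to $1$. As $\phi$ is nondecreasing and at most $1$,
\[
\int_\theta^1\phi\ge I:=(1-\theta)\Big(1-\frac x4\Big),\qquad\int_\theta^1\phi\,(1-\rho^2)\ge I^2-\frac{I^3}3 .
\]
Extend $\phi$ by $1$ on $[1,1+\eta]$, which is allowed for $\eta\le(x-1)_+$. For (c), take $\eta=\min(0.4,(x-1)_+)$; then $I\ge0.345$ and $2I+\eta\ge1.09$. For (b), take $\eta=\min(3I/4,(x-1)_+)$; then $I+\eta\ge\frac34(1-\theta)\ge\frac12(1-\theta^2)$. In both cases \eqref{balance} holds.
\end{proof}

\subsection{A Comparison Principle}

For $a>0$ and a radial measure $m$, let $J_a(r)=\int A\one_{|\cdot|>a}(v,v_*)\,m(dv_*)$, where $|v|=r$. This function is locally absolutely continuous, except for a jump $-\nu_m(a)$ at $r=a$.

\begin{lemma}\label{monotone}
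If $m$ is admissible and has finite moments, then $J_a'\ge0$ almost everywhere.
\end{lemma}

\begin{proof}
Let $w$ be as in Lemma~\ref{shape}, and set
\[
\st=(1-r\partial_r)W(r,R,\rho),\qquad\sff=(1-r\partial_r)W(R,r,\rho).
\]
Counting the grains that enter and leave $\{|v|\le a\}$ gives $\beta^2r^2J_a'(r)=\int(\sT+\sF)\,w(R)\,dR$, where
\[
\sT=\int_0^a\rho\,\st\,d\rho+\beta^2r^2R\,\partial_r\nu(r,R)\one_{r<a},\qquad
\sF=\int_0^a\rho\,\sff\,d\rho+\beta^2r^2R\,\partial_r\nu(r,R)\one_{R<a}.
\]
Both $\sT$ and $\sF$ vanish for large $a$, and $\partial_r\nu\ge0$. By scaling we take $r=1$. The derivatives of \eqref{W} are listed below. In each row $\rho_*$ refers to the corresponding kernel, and the entry is $0$ wherever $W$ vanishes.
\[
\renewcommand{\arraystretch}{1.25}
\begin{array}{l|c|c|c}
&\text{inner}&\text{middle}&\text{outer}\\\hline
\st,\ \rho<1&2\rho&qR+\rho+(qR^2-\rho^2)/\rho_*&2qR\\
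\st,\ \rho>1&0&qR-\rho+(qR^2-\rho^2)/\rho_*&2(qR^2-\rho^2)/\rho_*\\
\sff,\ \rho<R&2\rho&(R-\rho)(R+\rho-\rho_*)/\rho_*&0\\
\sff,\ \rho>R&2R&R-\rho+(R^2-\rho^2)/\rho_*&2(R^2-\rho^2)/\rho_*
\end{array}
\]

\emph{Step 1: $\sT\ge0$.} For $\rho<1$, \eqref{rhostar} shows that $\st\ge0$. Moreover
\begin{equation}\label{t2rho}
\st\ge2\rho\qquad\text{if }\rho<1\text{ and }R\ge R_0:=\max(\rho/q,\eps/\beta).
\end{equation}
For $\rho>1$, $\st$ is nonincreasing beyond the inner zone, as long as $W>0$. Indeed $(qR^2-\rho^2)/\rho_*=q\rho_*-1/\rho_*$ decreases, and the jump at $\xi_+$ is $1-1/\rho_*\le0$. So, as a function of $a>1$, $\sT$ starts from a nonnegative value, increases, and then decreases to $0$.

\emph{Step 2: the negative part of $\sF$.} Suppose $R\le1$. Then $\sff\ge0$ for $\rho<R$, by \eqref{rhostar} and $\eps\le1/4$. For $\rho>R$, $\sff$ is nonnegative in the inner zone and nonpositive afterwards. Hence $\sF\ge0$, as in Step 1. Also $\sff\ge0$ for all $\rho<q$, since $R<\rho<q$ implies $\rho<\beta-\eps R$.

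Suppose now $R>1$, and put $y=\eps R$. The middle zone is $|y-\beta|<\rho<y+\beta$, and it lies below $R$. Clearly $\sF\ge0$ for $a<|y-\beta|$ and for $a>R$. For $y+\beta\le a<R$, the identity $\int_0^R\rho\,W(R,r,\rho)\,d\rho=\beta^2(rR^2+r^3/3)-\frac23q^2r^3$ gives
\begin{equation}\label{plateau}
\sF=\tfrac23(2q^2-\beta^2)\ge0.105 .
\end{equation}
Thus $\sF$ can be negative only when $a$ is in the middle zone. There $-\sff$ equals
\[
\Upsilon(\rho)=R-\rho-\frac{R^2-\rho^2}{\rho_*}=R-\rho-q\Big(\rho_*-\frac1{\rho_*}\Big).
\]
This function is convex on $(-R,R)$, its odd part is $-\rho$, and
\[
\Upsilon(y\mp\beta)=\pm\frac{\beta(R\pm1)}{(1+\eps)R\pm\eps}.
\]
Its values at $|y-\beta|$ and $y+\beta$ are at most $\beta$. Therefore
\begin{equation}\label{fbeta}
\sff\ge-\beta\qquad\text{for }\rho<R .
\end{equation}
For $a$ in the middle zone we have $-\sF=\int_{y-\beta}^a\rho\Upsilon\,d\rho$, whatever the sign of $y-\beta$. The chord of $\Upsilon$ over $[y-\beta,y+\beta]$ is $k(y+d-\rho)$, with
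\[
k=\frac{(1+\eps)R^2-\eps}{(1+\eps)^2R^2-\eps^2}\le\frac1{1+\eps},\qquad
0<d=\frac{\beta R}{(1+\eps)R^2-\eps}\le\frac{\beta\eps}y .
\]
The chord minus $\Upsilon$ is nonnegative on this interval and has odd part $(1-k)\rho$. Replacing $\Upsilon$ by its chord therefore increases the integral. With $z=a-y\in(-\beta,\beta)$, and using $\eps/\beta\le1/3$, we get
\begin{equation}\label{Fneg}
-\sF\le k\Big[yd(z+\beta)+\frac{y-d}2(\beta^2-z^2)-\frac{z^3+\beta^3}3\Big]
\le\frac{\beta^2-z^2}{1+\eps}\Big(\frac y2+\frac{\eps z}\beta\Big)_+ .
\end{equation}

\emph{Step 3: the case $a>1$.} Consider $R>1$ such that $a$ is in the middle zone. If $R\le2$, put $j=\eps(R-1)\le1/4$, so that the zone ends at $1+j$. On $[a,1+j]$ we have $\rho(R-\rho)\le1$, $\rho_*\ge1+5j$ and $R+\rho-\rho_*\le\rho-j$. By \eqref{plateau},
\[
\sF\ge0.105-\frac{j-j^2/2}{1+5j}>0 .
\]
If $R>2$, then $R\ge R_1:=(a+\eps)/\beta$. For all $R\ge R_1$, the table gives $\sT=\frac23(1+\beta^2)\ge\frac43\beta$.

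When $a\le\frac32+5\eps$, \eqref{Fneg} gives $-\sF\le\beta^2(\frac54+3\eps)/(1+\eps)\le\frac43\beta$. Hence $\sT+\sF\ge0$ for every $R$.

When $a>\frac32+5\eps$, the condition $|z|<\beta$ forces $y\ge\frac12+6\eps\ge\max(8\eps,\sqrt{12\eps})$. Then $\theta=R_1/R\le\frac\eps\beta(1+\frac1y)$ satisfies $\theta\le1/2$ and $\theta^2\le1.2\,\eps\le1-\beta^2$. Lemma~\ref{shape}(b) gives $Rw(R)\le2\beta^{-2}\int_{R_1}^\infty w$. On the other hand, $z/y=z/a+z^2/(ay)$ and $ay\ge3/4$, so \eqref{Fneg} gives
\[
\int\sF_-\,\frac{dR}R\le\frac1{1+\eps}\Big(\frac23\beta^3+\frac{16}{45}\eps\beta^4\Big)\le\frac23\beta^3 .
\]
Hence $\int\sF_-w\le\frac43\beta\int_{R_1}^\infty w\le\int\sT w$.

\emph{Step 4: the case $q\le a<1$.} Let $R>1$ and $\rho<1$. If $\rho\le qR$, then $\st+\sff\ge2\rho-\beta$ by \eqref{t2rho} and \eqref{fbeta}. If $\rho\ge qR$, then $\sff\ge0$ by \eqref{rhostar}. In particular $\st+\sff\ge0$ for $\rho\ge\beta/2$. Thus $\sT+\sF\ge\int_0^q\rho(2\rho-\beta)\,d\rho\ge0$.

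\emph{Step 5: the case $a<q$.} Here $\sT+\sF\ge\int_0^a\rho(\st+\sff)\,d\rho$. By Steps 2 and 4, it remains to prove that
\begin{equation}\label{last}
\int(\st+\sff)\,w(R)\,dR\ge0\qquad\text{for each }\rho<\beta/2 .
\end{equation}
Let $R_\pm=(\beta\pm\rho)/\eps$. We have $\sff\ge0$ outside $[R_-,R_+]$, and $\sff=2\rho$ on $[R_0,R_-]$. Inside $[R_-,R_+]$, write $\eps R=\beta+x$ with $|x|\le\rho$, and put $Z=(1+\eps)R+\eps\ge5(\beta-\rho)$. From $\rho_*\le Z$ and $R^2/Z\ge2\beta R-\beta^2Z$ we obtain
\begin{equation}\label{window}
-\sff\le\beta-\rho+(1-\beta\eps)x+\frac{\rho^2}{5(\beta-\rho)} .
\end{equation}

Suppose first $\rho\le\beta/3$. Then $R_0\le\frac5{24}R_-$. The right side of \eqref{window} is positive, and its integral over $[R_-,R_+]$ is at most $1.05\cdot2\rho R_-$. Let $\Psi(R)=\int_{R_0}^\infty w+\int_{R_0}^Rw$. For $R\ge R_-$, Lemma~\ref{shape}(c) says that $1.05\,R\Psi'\le\Psi$. So $\Psi/R$ decreases there, and $w\le\Psi(R_-)/(1.05R_-)$. Hence $\int\sff_-w\le2\rho\Psi(R_-)$, which by \eqref{t2rho} is at most $\int(\st+\sff_+)w$.

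Suppose now $\beta/3\le\rho<\beta/2$. Then $R_0\le\frac5{12}R_-$ and $R_+\le4\rho/\eps$. By \eqref{t2rho} and \eqref{window}, $(\st+\sff)_-\le(\beta-2.8\rho+(1-\beta\eps)x)_+$ on $[R_-,R_+]$. Since $1-\beta\eps\ge13/16$, the integral of this bound in $x$ is at most $\frac12(\beta-1.8\rho)^2\le0.18(\beta-\rho)^2$. Therefore
\[
\int(\st+\sff)_-R\,dR\le0.72\,\rho R_-^2,\qquad\int_{R_0}^{R_-}(\st+\sff)R\,dR\ge1.65\,\rho R_-^2 .
\]
Lemma~\ref{shape}(a) now gives \eqref{last}.
\end{proof}

Order preservation yields a contraction property, as in the classical argument of M.~Crandall and L.~Tartar \cite{CT}. For a radial measure $h$ of zero mass, let
\[
T_h(a)=h(|v|>a),\qquad D_\pm(h)=\int_0^\infty(T_h(a))_\pm\,2a\,da .
\]

\begin{proposition}\label{kato}
Let $h_t$ be radial measures of zero mass with $\partial_th=\LL_{m_t}h+S_t$, where $m_t$ is admissible and all moments are locally bounded. Then, for $t\ge t_1$,
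\[
D_\pm(h_t)\le D_\pm(h_{t_1})+\int_{t_1}^t\!\int|v|^2\,|S_s|(dv)\,ds .
\]
\end{proposition}

\begin{proof}
Integrating by parts, $T=T_h$ solves
\[
\partial_tT(a)=\int_0^\infty J_a'(r)T(r)\,dr-\nu_m(a)T(a)+S(|v|>a).
\]
By Lemma~\ref{monotone}, $T_\pm$ is a subsolution of this equation with $|S|$ in place of $S$. We integrate against $2a\,da$. The first two terms give $\int T_\pm(r)\,\partial_r\big(\int2aJ_a(r)\,da\big)dr$. This is nonpositive, because $\int2aJ_a(r)\,da=-\beta\eps\int|v-v_*|^3m(dv_*)$ is nonincreasing in $r=|v|$.
\end{proof}

\subsection{Convergence and Anomalous Cooling Process}

\begin{proof}[Proof of Theorem \ref{main}]
Let $G$ be the radial profile of Theorem~\ref{known}. Since $\nu_{G_s}\ge1/(Cs)$, we may let $t_1\to0$ in \eqref{duhamel}, which shows that each $G_t$ is admissible. Given a solution $f$, define the admissible measures
\[
\tilde f_t=\int_1^te^{-\bar N_{s,t}}\,Q^+(\bar f_s,\bar f_s)\,ds,\qquad\bar N_{s,t}=\int_s^t\nu_{\bar f_{s'}}\,ds' .
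\]
All moments of $\tilde f_t^\sharp$ are bounded, because $\nu_{\bar f}\ge|v|$ and \eqref{survival} give $e^{-\bar N_{s,t}}\le C(s/t)^{1/2}e^{-(t-s)|v|/2}$. Theorem~\ref{iso}(iii), with $\delta<1$, gives
\[
|N_{s,t}-\bar N_{s,t}|\le Cs^{-\delta},\qquad\|Q^+(f_s,f_s)-Q^+(\bar f_s,\bar f_s)\|_0\le Cs^{-1-\delta}.
\]
Comparing with \eqref{duhamel} and decreasing $\delta$, we get $\|\bar f_t^\sharp-\tilde f_t^\sharp\|_3\le Ct^{-\delta}$.

For a time shift $\tau$, the difference $h_s=\bar f_s-G_{s+\tau}$ satisfies the assumptions of Proposition~\ref{kato}, with
\[
m_s=\tfrac12(\tilde f_s+G_{s+\tau}),\qquad
S=\overline{Q(f,f)}-Q(\bar f,\bar f)+\tfrac12\LL_{\bar f-\tilde f}\,h .
\]
Fix a large $t$ and put $n=t^{\delta/17}$. To estimate $D_+$, choose $t_1=t/n$ and $t_1+\tau=t/n^4$. To estimate $D_-$, choose $t_1=t/n^4$ and $t_1+\tau=t/n$.

For two probability measures one has $(T_1-T_2)_+\le T_1(1-T_2)$, where $T_1,T_2$ are the tail functions of their speeds. With either choice, the first measure is taken at time $t/n$ and the second at time $t/n^4$. The moment bounds, \eqref{survival} and the boundedness of $G$ thus give
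\[
D_\pm(h_{t_1})\le C\Big[\Big(\frac nt\Big)^3\frac t{n^4}+\Big(\frac nt\Big)^2\frac{n^4}t\Big]\le\frac C{nt^2}.
\]
For $s\in[t_1,t]$, both $s$ and $s+\tau$ are at least $t/n^4$. So the source contributes at most $Ct\,(n^4/t)^{3+\delta}\le C/(nt^2)$. Finally $|\tau|\le t/n$, so that
\[
D_\pm(G_{t+\tau}-G_t)\le|\E(G_{t+\tau})-\E(G_t)|\le\frac C{nt^2}.
\]
Proposition~\ref{kato} therefore gives $D_\pm(\bar f_t^\sharp-G)\le C/n$.

Let $T$ be the tail function of $\bar f_t^\sharp-G$. Since $|T|\le1$, we have $(\int|T|\,da)^2\le\int|T|\,2a\,da\le C/n$. Coupling the two radial measures along rays shows that their Wasserstein distance of order one is at most $Cn^{-1/2}$. Hence $\|(\bar f_t^\sharp-G)*\chi_\lambda\|_0\le C\lambda^{-1}n^{-1/2}$. Lemma~\ref{regular} applies to $\bar f_t^\sharp$ and to $G$, and \eqref{interp} yields an algebraic rate for $\|\bar f_t^\sharp-G\|_0$. Theorem~\ref{iso}(iii) and the moment bounds give the stated convergence.

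If $G'$ is another profile, we apply this to the solution $G'_{1+t}$ and obtain $G'=G$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Following \cite{Rey}, write $f_t=g_{V(t)}$, so that $g$ solves \eqref{boltz}. We have $V(t)\to\infty$ as $t\to T_c$. This is clear if $T_c=\infty$, and otherwise it holds because, by \eqref{duhamel}, the energy of $g$ cannot vanish in finite time. Theorem~\ref{main} gives the convergence to $G$, and $\E(f_t)=(c_GV)^{-2}(1+O(V^{-\delta}))$. Hence
\[
V'=(c_GV)^{2\alpha}\big(1+O(V^{-\delta})\big).
\]
Integrating this equation in each of the three cases gives the result.
\end{proof}

\section*{Summary and Perspectives}

For three-dimensional hard spheres with $e\ge1/2$, we have shown that the homogeneous cooling state is unique and globally attractive, with no symmetry or integrability assumption on the data. In particular, no bifurcation of the profile occurs in this range. Anomalous gases blow up along the same profile.

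The proof does not cover $e<1/2$. We do not expect the value $1/2$ to have a physical meaning: it is close to the point where the bounds of Propositions~\ref{spread} and~\ref{coercive} stop beating the exponent $3/2$, and it is also used in Section~\ref{s3}. Our convergence exponent is far from the value $1$ suggested by time translations of the self-similar solution. Other dimensions and cross sections would require new computations.

\appendix
\section{Known Results on the Granular Gases Equation}

\begin{theorem}[\cite{MMR}, and \cite{MM2}, Theorem 1.1]\label{known}
Let $e\in(0,1)$. For every centred probability density with three moments, equation \eqref{boltz} has a unique global solution in $C(\R_+;L^1_2)\cap L^\infty_{\rm loc}(\R_+;L^1_3)$, where $L^1_k$ carries the norm $\|\cdot\|_k$. Moreover, there is a smooth radial probability density $G$ such that $Q(G,G)=\nabla\cdot(vG)$ and $0<G(v)\le A_1e^{-A_2|v|}$ for some $A_1,A_2>0$.
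\end{theorem}

The appearance of moments is also classical \cite{BGP,MMR}. We recall the argument, with the truncation of \cite{MW}, because we use it for measures.

\begin{lemma}\label{moments}
For every solution and every $k\ge0$, $m_k(t):=\int|v|^kf_t(dv)\le C_kt^{-k}$ for all $t>0$.
\end{lemma}

\begin{proof}
By \eqref{haffup} and H\"older's inequality, it is enough to treat integers $k\ge3$. By homogeneity and compactness, there is $c>0$ such that
\[
\int(|v'|^k+|v_*'|^k)\,d\sigma\le(1-c)(|v|^2+|v_*|^2)^{k/2}.
\]
Let $\phi_n(x)$ equal $x^{k/2}$ on $[0,n]$ and its tangent beyond $n$. For $\psi=\phi_n(|v|^2)$, write $A\psi=A_1-A_2$, where
\[
A_1=|u|\big(\phi_n(|v|^2+|v_*|^2)-\psi(v)-\psi(v_*)\big)\le C|u|\big(|v|^{k-2}|v_*|^2+|v|^2|v_*|^{k-2}\big).
\]
We have $A_2\ge0$ by superadditivity of $\phi_n$, and $\lim_nA_2\ge c|u||v|^k$. Fatou's lemma and $\nu_f\ge|v|$ give
\[
m_k'\le-\frac c2\,m_{k+1}+C(m_{k-1}m_2+m_{k-2}m_3),
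\]
in integrated form, from any time at which $m_k$ is finite. By induction on $k$, all moments are locally bounded on $(0,\infty)$. The inequalities of H\"older and Young, with \eqref{haffup}, then give $m_k'\le-\frac c4m_k^{1+1/k}+Ct^{-k-1}$. For $C_k$ large, $C_k(t-t_1)^{-k}$ is a supersolution on $(t_1,\infty)$ for every $t_1>0$. We conclude by letting $t_1\to0$.
\end{proof}

\end{document}
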